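# CARDINAL INVARIANTS $\mathfrak p_\kappa$, $\mathfrak t_\kappa$ AND $\mathfrak b_\kappa$

Claude

*Autonomous unpublished manuscript*

ABSTRACT: For regular uncountable $\kappa$, the theorem of Shelah and Spasojević prescribing $\mathfrak t_\kappa$, $\mathfrak b_\kappa$ and $2^\kappa$ is extended to prescribe $\mathfrak p_\kappa$ as well. In particular, $\mathfrak p_\kappa<\mathfrak t_\kappa$ is consistent with $\kappa^{<\kappa}=\kappa$, and the least value of $\mathfrak p_\kappa$ at which this can happen is $\kappa^{+\omega}$.

## §1. Introduction

Let $\kappa$ be regular and uncountable. Shelah and Spasojević [7] proved that if $\kappa^{<\kappa}=\kappa$ then $2^\mu=2^\kappa$ for regular $\mu$ with $\kappa\le\mu<\mathfrak t_\kappa$. They also forced prescribed values for $\mathfrak t_\kappa$, $\mathfrak b_\kappa$ and $2^\kappa$. Garti [3] studied the pseudo-intersection number $\mathfrak p_\kappa$. Assuming $\kappa^{<\kappa}=\kappa$, he showed that $\mathfrak p_\kappa=\kappa^+$ implies $\mathfrak t_\kappa=\kappa^+$, and that ${\rm cf}(\mathfrak p_\kappa)\ne\kappa$. After Malliaris and Shelah [5] proved $\mathfrak p=\mathfrak t$, Fischer, Montoya, Schilhan and Soukup [1] investigated whether $\mathfrak p_\kappa=\mathfrak t_\kappa$ and left the question open.

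This paper answers it negatively. Theorem 16 adds $\mathfrak p_\kappa$ to the values prescribed in [7]. Over a model of GCH, every limit cardinal $\nu>\kappa$ with ${\rm cf}(\nu)\ne\kappa$ can be made the value of $\mathfrak p_\kappa$, with $\mathfrak p_\kappa<\mathfrak t_\kappa$ and $\kappa^{<\kappa}=\kappa$. The restriction on the cofinality is necessary by Garti's theorem. The smallest of these values is optimal, since Theorem 6 shows that $\mathfrak p_\kappa=\mathfrak t_\kappa$ whenever $\kappa^{<\kappa}=\kappa$ and $\mathfrak p_\kappa<\kappa^{+\omega}$. It also follows that the hypothesis $\kappa^{<\kappa}=\kappa$ cannot be removed from the first theorem of [7] quoted above. Successor values of $\mathfrak p_\kappa$ above $\kappa^{+\omega}$ are not settled here.

The singular values contradict [1, Theorem 1.5], which asserts that $\mathfrak p_\kappa$ is regular. They also contradict the remark ${\rm cf}(\mathfrak p_\kappa)>\kappa$ in the introduction of [3], where only ${\rm cf}(\mathfrak p_\kappa)\neq\kappa$ is proved. The argument of [1] applies a higher analogue of Bell's theorem to forcings which add a slalom on a club. That theorem requires the stem of a lower bound of a short decreasing sequence to be determined by the stems in the sequence. The lower bounds exhibited in [1] depend on the side conditions as well. No result of [1] is used below.

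## §2 Conventions and elementary facts

A set is *small* if it has size less than $\kappa$, and $A\subseteq^*B$ means that $A\setminus B$ is small. A family has the *strong intersection property* (SIP) if the intersection of every small subfamily has size $\kappa$. A *pseudo-intersection* of a family is a set of size $\kappa$ which is $\subseteq^*$ each member. Let

- $\mathfrak p_\kappa$ be the least size of a family in $[\kappa]^\kappa$ with the SIP and no pseudo-intersection,
- $\mathfrak t_\kappa$ be the least regular $\tau\ge\kappa$ such that some $\subseteq^*$-decreasing $\tau$-sequence in $[\kappa]^\kappa$ has no pseudo-intersection,
- $\mathfrak b_\kappa$ be the least size of a subset of $\kappa^\kappa$ unbounded under eventual domination.

The sequences in the definition of $\mathfrak t_\kappa$ automatically have the SIP. This is the tower number of [1, 3], and it is the one used in the proofs in [7]. Forcing terminology follows [4].

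**Fact 1.**

(a) $\kappa^+\le\mathfrak p_\kappa\le\mathfrak t_\kappa\le\mathfrak b_\kappa$ (see [7, Lemma 1] for the last inequality).

(b) [7, Theorem 7] If $\kappa^{<\kappa}=\kappa$ and $\mu$ is regular with $\kappa\le\mu<\mathfrak t_\kappa$, then $2^\mu=2^\kappa$.

(c) [3] If $\kappa^{<\kappa}=\kappa$, then ${\rm cf}(\mathfrak p_\kappa)\ne\kappa$.

Three standard facts will be used. Fewer than $\mathfrak b_\kappa$ clubs have a pseudo-intersection. If $\mathcal K\subseteq[\kappa]^\kappa$ and $|\mathcal K|<\mathfrak b_\kappa$, then $\kappa$ can be cut into consecutive bounded intervals $I_\xi$ $(\xi<\kappa)$ so that each $A\in\mathcal K$ meets $I_\xi$ for all large $\xi$. If also $\kappa^{<\kappa}=\kappa$, there are small sets $Y_\xi\subseteq\mathcal P(I_\xi)$ such that each $A\in\mathcal K$ has $A\cap I_\xi\in Y_\xi$ for all large $\xi$.

**Lemma 2.** Adding any number of Cohen reals does not change $\mathfrak p_\kappa$, $\mathfrak t_\kappa$ or $\mathfrak b_\kappa$.

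Proof: By the ccc, every new function in $\kappa^\kappa$ is bounded by an old one, so $\mathfrak b_\kappa$ is unchanged. Every new small set of ordinals is covered by an old small set, so the SIP persists. If $c$ forces that $\dot B$ is a pseudo-intersection of an old family, then by the ccc $\{x: c\not\Vdash x\notin\dot B\}$ is an old pseudo-intersection. So $\mathfrak p_\kappa$ and $\mathfrak t_\kappa$ do not increase.

Now suppose $\langle\dot A_\gamma:\gamma<\tau\rangle$ is forced to have the SIP. Assume that either $\tau<\mathfrak p_\kappa$, or $\tau<\mathfrak t_\kappa$ is regular, $\tau\geq\kappa$, and the sequence is forced to be $\subseteq^*$-decreasing. The forcing is isomorphic to each of its cones, so it suffices to find one condition forcing a pseudo-intersection. For small $a\subseteq\tau$ let
$$Y^n_a=\{(x,c): |c|\le n\ \wedge\ c\Vdash x\in\textstyle\bigcap_{\gamma\in a}\dot A_\gamma\}.$$
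For each $a$, some $Y^n_a$ has unboundedly many first coordinates. A single $n$ works for all $a$, since countably many counterexamples could be united. Take the least such $n$. Then there are $a_0$ and $x_0$ such that $|c|=n$ whenever $(x,c)\in Y^n_{a_0}$ and $x\ge x_0$. The statement $x\in\bigcap_{\gamma\in a_0}\dot A_\gamma$ has countable support, so for each $x\ge x_0$ there are only countably many such $c$.

The sets $\{(x,c)\in Y^n_{a_0\cup\{\gamma\}}:x\ge x_0\}$ therefore have the SIP inside a set of size $\kappa$. In the second case they are $\subseteq^*$-decreasing, by the ccc. Let $Y$ be a pseudo-intersection of them. By the ccc some condition forces that $\{x:\exists c\in\dot G\ (x,c)\in Y\}$ is unbounded, and this set is as required. $\square$

## §3 Combinatorics

Assume $\kappa^{<\kappa}=\kappa$ throughout this section. The aim is to show that $\mathfrak p_\kappa<\mathfrak t_\kappa$ implies $\mathfrak p_\kappa\ge\kappa^{+\omega}$. A filter with $\kappa^{+n}$ generators is first replaced by one built from finitely many decreasing sequences. These are then removed one at a time, using minimal ordinal functions in the manner of Galvin and Hajnal [2]. The use of intervals supplied by $\mathfrak b_\kappa$ also appears in [1].

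A *filter* will mean a proper $\kappa$-complete filter on a set of size $\kappa$ which contains all complements of small sets.

**Definition 3.** Let $F$ be a filter, let $\tau\ge\kappa$ be regular, and let $\langle K_\beta:\beta<\tau\rangle$ be $F$-positive sets, decreasing modulo $F$. Then $F+\langle K_\beta\rangle$ is the filter of all supersets of the sets $A\cap K_\beta$ with $A\in F$. A filter has *type* $\langle\tau_1,\dots,\tau_n\rangle$ if it is obtained from the filter of complements of small sets by $n$ such steps, with sequences of these lengths.

**Lemma 4.** Suppose $\mathfrak p_\kappa<\mathfrak t_\kappa$. If $F$ has type $\langle\tau_1,\dots,\tau_n\rangle$, where $\tau_j<\mathfrak p_\kappa$ for $j<n$ and $\tau_n\le\mathfrak p_\kappa$, then $F$ has a pseudo-intersection.

Proof: The case $n=1$ holds by the definition of $\mathfrak t_\kappa$. Let $n>1$ and argue by induction, with $F$ on $\kappa$. Let $\langle V_\alpha:\alpha<\tau_1\rangle$ be the first sequence. Let $\mathcal K$ consist of the intersections of one set from each sequence. Every member of $F$ almost contains a member of $\mathcal K$, and $|\mathcal K|<\mathfrak b_\kappa$. Fix $I_\xi$ and $Y_\xi$ for $\mathcal K$ as in §2.

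Let $R_\alpha$ be the set of pairs $(\xi,g)$ with $g:I_\xi\to\kappa$ such that $g(x)<g(y)$ whenever $x\in I_\xi\setminus V_\alpha$ and $y\in I_\xi\cap V_\alpha$. If $a\subseteq\tau_1$ is small and $\xi$ is large, the function $g(x)={\rm otp}\{\alpha\in a:x\in V_\alpha\}$ works for all $\alpha\in a$. Since $\tau_1<\mathfrak p_\kappa$, there are an unbounded $S\subseteq\kappa$ and a function $g$ such that, for each $\alpha$, $(\xi,g\restriction I_\xi)\in R_\alpha$ for all large $\xi\in S$.

For $A\in\mathcal K$ and $\xi\in S$ let $h_A(\xi)=\sup\{g(x)+1:x\in A\cap I_\xi\}$. Eventual strict domination on $S$ is well founded, so choose $A_0\in\mathcal K$ with $h=h_{A_0}$ minimal among the $h_A$. Then:

(i) if $A\in\mathcal K$ and $A\subseteq^*A_0$, then $h_A(\xi)=h(\xi)$ for unboundedly many $\xi\in S$;

(ii) for each $\alpha$ and all large $\xi\in S$, there is $w<h(\xi)$ with $\{x\in I_\xi:g(x)\ge w\}\subseteq V_\alpha$.

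For (ii), take $w=g(y)$ with $y\in A_0\cap V_\alpha\cap I_\xi$.

Let $X$ be the set of $(\xi,b)$ with $\xi\in S$, $\emptyset\ne b\in Y_\xi$ and $\sup\{g(x)+1:x\in b\}=h(\xi)$. For $A\subseteq\kappa$ put
$$A^\sharp=\{(\xi,b)\in X:\exists w<h(\xi)\ \ \{x\in b:g(x)\ge w\}\subseteq A\}.$$
This operation preserves inclusions and finite intersections. By (i), $|A^\sharp|=\kappa$ for $A\in F$. By (ii), $X\setminus V_\alpha^\sharp$ is small. So the sets $A^\sharp$ $(A\in F)$ generate a filter of type $\langle\tau_2,\dots,\tau_n\rangle$. By induction it has a pseudo-intersection, which can be taken of the form $\{(\xi,b_\xi):\xi\in S'\}$.

For each $\alpha$ consider the pairs $(\xi,w)$ as in (ii) with $\xi\in S'$. These sets form a $\subseteq^*$-decreasing $\tau_1$-sequence, so they have a pseudo-intersection $\{(\xi,w_\xi):\xi\in S''\}$. Let
$$B=\bigcup_{\xi\in S''}\{x\in b_\xi:g(x)\ge w_\xi\}.$$
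Then $B\subseteq^*V_\alpha$ for all $\alpha$, and $|B\cap A|=\kappa$ for all $A\in F$. So the restriction of $F$ to $B$ has type $\langle\tau_2,\dots,\tau_n\rangle$, and the induction hypothesis applies again. $\square$

Call $F$ an *image* of $F'$ if there is a map $\pi$ such that $A\in F$ iff $\pi^{-1}A\in F'$. In that case $\pi$ sends a pseudo-intersection of $F'$ to a pseudo-intersection of $F$. The next lemma produces the filters to which Lemma 4 applies.

**Lemma 5.** Suppose $\kappa^{+n}\le\mathfrak p_\kappa<\mathfrak t_\kappa$. Every filter generated, as a $\kappa$-complete filter, by $\kappa^{+n}$ sets is an image of a filter of type $\langle\kappa,\kappa^+,\dots,\kappa^{+n}\rangle$.

Proof: For $n=0$, intersect initial segments of the list of generators. For the inductive step let $\chi=\kappa^{+(n-1)}$, and let $F$ be generated by $A_\beta\subseteq\kappa$ $(\beta<\chi^+)$. Fix distinct $u_\alpha\in2^\kappa$ $(\alpha<\chi)$ and surjections $e_\beta:\chi\to\beta$ $(0<\beta<\chi^+)$.

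By recursion choose sequences $z_\beta=\langle(A_\beta\cap\xi,\varphi^\beta_\xi):\xi<\kappa\rangle$ of elements of $H(\kappa)$. Let $\varphi^0_\xi=\emptyset$. For $\beta>0$, consider the demands
$$\varphi(u_\alpha\restriction\xi)=z_{e_\beta(\alpha)}\restriction\xi\qquad(\alpha<\chi)$$
on a pair $(\xi,\varphi)\in H(\kappa)$. Any small set of them can be met for all large $\xi$. Since $\chi<\mathfrak p_\kappa$, there are an unbounded $S_\beta$ and nonempty functions $\varphi^\beta_\xi$ $(\xi\in S_\beta)$ which meet each demand for all large $\xi\in S_\beta$. Put $\varphi^\beta_\xi=\emptyset$ for $\xi\notin S_\beta$.

For a limit $\varepsilon<\kappa$ and $y=\langle(a_\xi,\varphi_\xi):\xi<\varepsilon\rangle$, let $A(y)=\bigcup_\xi a_\xi$. Suppose $\varphi_\xi\ne\emptyset$ for cofinally many $\xi$. For $u\in2^\varepsilon$, let $y*u$ be the sequence $y'$ of the same form and length, if there is one, with $\varphi_\xi(u\restriction\xi)=y'\restriction\xi$ for all large such $\xi$. As $\chi^+<\mathfrak b_\kappa$, there is an unbounded set $C$ of limit ordinals almost contained in the set of limit points of each $S_\beta$. For all $\alpha$ and $\beta>0$,
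$$(z_\beta\restriction\varepsilon)*(u_\alpha\restriction\varepsilon)=z_{e_\beta(\alpha)}\restriction\varepsilon\quad\text{for all large }\varepsilon\in C.$$

Consider the triples $(x,\varepsilon,Y)$ with $x<\varepsilon\in C$ and $Y\subseteq2^\varepsilon$ small. Let $U_\alpha$ be the set of triples with $u_\alpha\restriction\varepsilon\in Y$. Let $F_1$ be generated by the $U_\alpha$ and the sets defined by $x\ge x_0$ $(x_0<\kappa)$. Let $K_\beta$ be the set of triples such that $x\in A(y)$ for every $y$ in the closure of $\{z_\beta\restriction\varepsilon\}$ under the partial maps $y\mapsto y*u$ $(u\in Y)$. By the last display, the $K_\beta$ decrease modulo $F_1$.

Given $\beta$ and a small $a\subseteq\chi$, let $c$ be the closure of $\{\beta\}$ under the maps $\gamma\mapsto e_\gamma(\alpha)$ $(\alpha\in a)$. It is small. If $x\in\bigcap_{\gamma\in c}A_\gamma$ and $\varepsilon\in C$ is large, then
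$$(x,\varepsilon,\{u_\alpha\restriction\varepsilon:\alpha\in a\})\in K_\beta\cap\bigcap_{\alpha\in a}U_\alpha.$$
So the $K_\beta$ are $F_1$-positive, and every set in $F'=F_1+\langle K_\beta\rangle$ projects onto a set in $F$. Since $K_\beta$ projects into $A_\beta$, the filter $F$ is an image of $F'$.

Finally, $F_1$ has $\chi$ generators, so it is the image under some $\sigma$ of a filter $F_2$ of type $\langle\kappa,\dots,\chi\rangle$. Then $F'$, and hence $F$, is an image of $F_2+\langle\sigma^{-1}K_\beta\rangle$. $\square$

The two lemmas together extend Garti's theorem from $\kappa^+$ to every $\kappa^{+n}$.

**Theorem 6.** If $\kappa^{<\kappa}=\kappa$ and $\mathfrak p_\kappa<\kappa^{+\omega}$, then $\mathfrak p_\kappa=\mathfrak t_\kappa$.

Proof: Suppose $\mathfrak p_\kappa=\kappa^{+n}<\mathfrak t_\kappa$. By Lemmas 5 and 4, the filter generated by a witness to $\mathfrak p_\kappa$ has a pseudo-intersection, a contradiction. $\square$

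## §4 Forcing

Until Theorem 16, fix cardinals $\kappa<\nu<\lambda\le\mu\le\theta$ with $\lambda,\mu$ regular. Assume that $\nu$ is a limit cardinal, that ${\rm cf}(\nu)\ne\kappa$, and that $\lambda=\nu^+$ if $\kappa<{\rm cf}(\nu)<\nu$. Assume that in the ground model $V$ the GCH holds below $\lambda$ and $\theta^{<\lambda}=\theta$. A *level* is a cardinal $\rho=\chi^{++}<\nu$ with $\chi\ge\kappa$. Write $\rho^-=\chi^+$, and note that $(\rho^-)^{<\kappa}=\rho^-$.

The plan is as follows. The forcing adds sets $E_\alpha\subseteq\kappa$ $(\alpha<\theta)$, the first $\nu$ of which will witness $\mathfrak p_\kappa\le\nu$. As in [7], it also destroys short towers and adds dominating functions. In addition it diagonalizes all families of size less than $\nu$. An ordinary iteration doing this would diagonalize $\{E_\alpha:\alpha<\nu\}$ too. To prevent that, a condition may make a *promise* (the term is borrowed from [6]). A promise lists conditions $r_\alpha$, and says that every later $x$ is omitted from some $E_\alpha$ with $r_\alpha$ in the generic filter. The main work is to show that promises do not obstruct the diagonalizations which are wanted.

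A *$\delta$-assignment* is a function whose domain is a small set of *coordinates* and whose values are subsets of $\delta$. A condition will be a triple $q=(\delta^q,s^q,R^q)$, where $\delta^q<\kappa$ is its *height*, $s^q$ is a $\delta^q$-assignment, and $R^q$ is a small set of *requirements*. A requirement has one of two forms, in each of which $\beta\le\delta^q$:

- $(i,\gamma,\beta)$, where $i\in{\rm dom}(s^q)$ is a non-Cohen coordinate and $\gamma<\tau_i$;
- $(X,\beta)$, where $X$ is a promise.

For such triples put $q\le p$ iff $\delta^q\ge\delta^p$, $R^q\supseteq R^p$, ${\rm dom}(s^q)\supseteq{\rm dom}(s^p)$, and $s^q(k)\cap\delta^p=s^p(k)$ for $k\in{\rm dom}(s^p)$. The extension is *pure* if the heights are equal.

Coordinates and promises have *stages* below $\lambda\cdot\mu$ (ordinal product). The set of conditions using only stages below $\xi$ is $\mathbb P_\xi$, and $\mathbb P=\bigcup_{\xi<\lambda\cdot\mu}\mathbb P_\xi$. A *$\xi$-name* is a set $\dot A\subseteq\kappa\times\mathbb P_\xi$ of size at most $\kappa$. Write
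$$\dot A[q]=\{y:\exists p\ge q\ (y,p)\in\dot A\},\qquad\dot A^G=\bigcup_{q\in G}\dot A[q].$$
The stages $\lambda\cdot(\zeta+1)$ are called *good*. They have cofinality $\lambda$. The next three definitions form a single recursion on stages.

**Definition 7.** The *Cohen coordinates* are the ordinals $\alpha<\theta$, and they precede all stages. At a good stage $\eta$ there are the following coordinates $i$, each tagged with its stage and kind.

(a) Each sequence $\langle\dot A^i_\gamma:\gamma<\tau_i\rangle$ of $\eta$-names, with $\tau_i<\nu$ a cardinal, is a *short* coordinate.

(b) Each such sequence with $\tau_i$ regular and $\nu\le\tau_i<\lambda$, together with $\eta$-names $\dot J^i_{\gamma\gamma'}$ $(\gamma<\gamma'<\tau_i)$, is a *long* coordinate.

(c) There is one *club* coordinate $\langle\dot A^i_\gamma:\gamma<\tau_i\rangle$. It lists all $\eta$-names $\dot A$ such that for every $q\in\mathbb P_\eta$ and $x<\kappa$, some $q'\le q$ in $\mathbb P_\eta$ has $\dot A[q']\not\subseteq x$.

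Let $M$ be a set of coordinates and pairs $(i,\gamma)$, and let $M_i=\{\gamma:(i,\gamma)\in M\}$. Let $\mathbb P[M]$ be the set of conditions $q$ such that ${\rm dom}(s^q)\subseteq M$, $(i,\gamma)\in M$ whenever $(i,\gamma,\beta)\in R^q$, and the domain (defined below) of each promise in $q$ is contained in $M$. Put $\mathbb P_\xi[M]=\mathbb P_\xi\cap\mathbb P[M]$.

Call $M$ *closed* if $(i,\gamma)\in M$ implies $i\in M$ and $\dot A^i_\gamma\subseteq\kappa\times\mathbb P[M]$, and if $\dot J^i_{\gamma\gamma'}\subseteq\kappa\times\mathbb P[M]$ for long $i$ and $\gamma<\gamma'$ in $M_i$. Let
$$\|M\|=|M|+\sup\{\tau_i:i\in M\text{ is short}\}.$$
Call $M$ *light* if $\|M\|<\nu$, or if ${\rm cf}(\nu)<\kappa$ and $\|M\|\le\nu$.

**Definition 8.** A *promise* of stage $\xi$ is a tuple $X=(\xi,M,L,\langle r_\alpha:\alpha\in Z\rangle)$ such that

(a) $M$, its *domain*, is a light closed set whose coordinates have stage below $\xi$;

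(b) $L$ is a nonempty small set of levels with no largest element, and $Z=\bigcup_{\rho\in L}Z_\rho$ with $Z_\rho\subseteq[\rho^-,\rho)$;

(c) $r_\alpha\in\mathbb P_\xi[M]$ and $\alpha\in{\rm dom}(s^{r_\alpha})$;

(d) for each short or long $i\in M$, either $|M_i|<\sup L$, or $i$ is long and $M_i$ has a small cofinal subset.

Let $\rho$ be a level, let $\langle r_\alpha:\alpha\in Z_\rho\rangle$ be conditions, let $D$ be a set of conditions, and let $f$ be a function on $D$. Call $\alpha\in Z_\rho$ *$(D,f)$-free* if the following holds. Whenever $q\in D$, $q\le r_\alpha$ and $t\supseteq s^q$ is a $\delta^q$-assignment, there are $\rho$ many $\alpha'\in Z_\rho$ for which some $q'\in D$ satisfies
$$q'\le r_{\alpha'},\qquad\delta^{q'}=\delta^q,\qquad f(q')=f(q),\qquad s^{q'}\cup t\text{ is a function}.$$
When $f$ is constant, say that $\alpha$ is *free in $D$*.

**Definition 9.** A triple $q$ as above is a *condition* if the following hold.

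(1) If $(i,\gamma,\beta)\in R^q$ and $y\in s^q(i)\setminus\beta$, then $y\in\dot A^i_\gamma[q]$ when $i$ is short or long, and $y=\sup(y\cap\dot A^i_\gamma[q])$ when $i$ is a club coordinate.

(2) If $(X,\beta)\in R^q$ and $\beta\le x<\delta^q$, then $q\le r_\alpha$ and $x\notin s^q(\alpha)$ for some $\alpha\in Z$.

(3) If $(X,\beta)\in R^q$ and $\rho\in L$, then $q\le r_\alpha$ for some $\alpha\in Z_\rho$ which is free in $\mathbb P_\xi[M]$.

Here $\xi,M,L,Z,r_\alpha$ are the components of $X$. For generic $G$ and a coordinate $k$, let $E_k$ be the union of the values $s^q(k)$ for $q\in G$.

**Observation 10.**

(a) The union of a decreasing sequence of fewer than $\kappa$ conditions is a condition. So is the union of two conditions of the same height with compatible assignments. Thus $\mathbb P$ is $\kappa$-closed and $\kappa^+$-cc. Also $|\mathbb P|\le\theta$.

(b) Deleting from $q$ everything of stage at least $\xi$ gives a condition $q\restriction\xi$. If $M$ is closed, deleting also everything not allowed in $\mathbb P[M]$ gives a condition $q\restriction(\xi,M)$. If $q\le p\in\mathbb P_\xi[M]$, then $q\restriction(\xi,M)\le p$.

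(c) A new coordinate with empty value, or a requirement $(i,\gamma,\delta^q)$, may be added to $q$. So may $(X,\delta^q)$, provided that (3) holds for it.

(d) Any $\kappa$ conditions lie in $\mathbb P[M]$ for some light closed $M$. If $\nu$ is regular or ${\rm cf}(\nu)<\kappa$, every light set is contained in a light closed set. In the remaining case there are no long coordinates, and unions of closed sets are closed.

Proof: Each instance of (1)–(3) is witnessed by weaker conditions, and it remains true in any triple below those witnesses. The witnesses have lower stage than the requirement, and they lie in $\mathbb P[M]$ when $M$ is closed and allows the requirement. This gives (b), (c) and the first part of (a). The chain condition follows from the $\Delta$-system lemma, and the size from $\theta^{<\lambda}=\theta$.

For (d), close off in $\omega$ steps. If $\nu$ is regular or ${\rm cf}(\nu)<\kappa$, lightness is preserved. Otherwise $\kappa$ conditions generate at most $\kappa$ objects together with at most $\kappa$ domains of promises, which are already closed. Their union is light since ${\rm cf}(\nu)>\kappa$. $\square$

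The following lemma supplies free indices.

**Lemma 11.**

(a) If $f$ has fewer than $\rho$ values, then fewer than $\rho$ elements of $Z_\rho$ fail to be $(D,f)$-free.

(b) If $M$ is closed and all $r_\alpha$ lie in $\mathbb P_\xi[M]$, then an index free in $\mathbb P$ is free in $\mathbb P_\xi[M]$.

(c) If $(X,\beta)\in R^q$ and $\rho\in L$, then for $\rho$ many $\alpha\in Z_\rho$ the condition $q$ has a pure extension below $r_\alpha$.

Proof: (a) Suppose $\rho$ many $\alpha$ fail, with counterexamples $q_\alpha,t_\alpha$. By the $\Delta$-system lemma there are $\rho$ many of them for which the $t_\alpha$ are pairwise compatible and the $q_\alpha$ have the same height and the same value under $f$. Then none of these is a counterexample.

(b) Replace $q'$ by $q'\restriction(\xi,M)$.

(c) Use (3), applying freeness to $q\restriction(\xi,M)$ and $t=s^q$. Then take $q\cup q'$. $\square$

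**Lemma 12.** Heights are unbounded in $G$. The sets $E_\alpha$ $(\alpha<\theta)$ are distinct and have the SIP.

Proof: Let $q\in\mathbb P$ and let $a\subseteq\theta$ be small. Apply Lemma 11(c) repeatedly and close off in $\omega$ steps. This gives a pure extension $q'$, with $a\subseteq{\rm dom}(s^{q'})$, such that for every promise in $q'$ there is $\alpha\in Z\setminus a$ with $q'\le r_\alpha$. Raise the height by one, putting $\delta^q$ into the values at the coordinates in $a$ and nowhere else. The result is a condition. The lemma follows by density and $\kappa$-closure. $\square$

Promises were introduced for the sake of the next lemma.

**Lemma 13.** In $V[G]$ the family $\{E_\alpha:\alpha<\nu\}$ has no pseudo-intersection.

Proof: Suppose $q_0$ forces that $\dot B\subseteq\kappa$ is one. Let $\sigma={\rm cf}(\nu)$ if ${\rm cf}(\nu)<\kappa$, and $\sigma=\omega$ otherwise. By recursion on $j<\sigma$ choose increasing levels $\rho_j$, decreasing conditions $q_j$, and increasing light closed sets $M^j$. Start with $M^0=\emptyset$ and take unions at limits. If ${\rm cf}(\nu)<\kappa$, take the $\rho_j$ cofinal in $\nu$. Otherwise take $\rho_j>\|M^j\|$, and also $\rho_j>{\rm cf}(\nu)$ when $\nu$ is singular.

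For each $\alpha\in[\rho_j^-,\rho_j)$ choose $r_\alpha\le q_j$, with $\alpha\in{\rm dom}(s^{r_\alpha})$, which forces $\dot B\setminus\delta^{r_\alpha}\subseteq E_\alpha$. There is a set $Z_{\rho_j}$ of $\rho_j$ many such $\alpha$ for which the $r_\alpha$ have the same height and lie in $\mathbb P[M^{j+1}]$ for one light closed $M^{j+1}\supseteq M^j$. This follows from Observation 10(d). When $\kappa<{\rm cf}(\nu)<\nu$, first thin out so that the light closed sets for the individual $r_\alpha$ have a common bound below $\nu$ on $\|\cdot\|$.

Arrange also that for each long $i\in M^j$, the set $M^{j+1}_i$ has an element above all of $M^j_i$. This is possible since $\tau_i$ is regular and greater than $|M^j|$. By Lemma 11(a), let $q_{j+1}=r_\alpha$ for some $\alpha\in Z_{\rho_j}$ which is free in $\mathbb P$.

Let $M=\bigcup_jM^j$ and $L=\{\rho_j:j<\sigma\}$. Then $M$ is light and closed. A short $i\in M$ has $\tau_i<\sup L$, and for long $i\in M$ the set $M_i$ has a cofinal subset of size $\sigma$. So these data, with a large enough stage $\xi$, form a promise $X$.

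Let $q$ be the union of the $q_j$ and let $\delta=\delta^q$. By Lemma 11(b), $(X,\delta)$ may be added to $q$. The resulting condition forces that every $x\ge\delta$ is omitted from some $E_\alpha$ with $r_\alpha\in G$. Since $\delta^{r_\alpha}\le\delta$ for all $\alpha\in Z$, it forces $\dot B\subseteq\delta$, a contradiction. $\square$

Call a short or long coordinate $i$ *true* if it is forced that the sets $(\dot A^i_\gamma)^G$ have the SIP. For long $i$, require also that each $(\dot J^i_{\gamma\gamma'})^G$ is forced to be a nonempty set of ordinals $\beta$ satisfying $(\dot A^i_{\gamma'})^G\setminus\beta\subseteq(\dot A^i_\gamma)^G$. The central lemma says that a true coordinate can always receive a new point.

**Lemma 14.** Let $i$ be a true coordinate of stage $\eta$, and let $q\in\mathbb P$. There is $v\in\mathbb P_\eta$ such that every $r\le v$ in $\mathbb P_\eta$ has a common extension $r'$ with $q$ satisfying $s^{r'}(i)\not\subseteq\delta^q$.

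Proof: Omit the superscript $i$ from $\dot A_\gamma$ and $\dot J_{\gamma\gamma'}$. Call coordinates, promises and their requirements *high* if their stage is at least $\eta$, and *low* otherwise. For a condition $w$ let
$$\Gamma(w)=\{\gamma:\exists\beta\ (i,\gamma,\beta)\in R^w\}.$$
Say that $S\subseteq\tau_i$ *covers* $w$ if for each $\gamma\in\Gamma(w)\setminus S$ there are $\gamma'\in S$ above $\gamma$ and $\beta\le\delta^w$ with $\beta\in\dot J_{\gamma\gamma'}[w]$. For short $i$ this just means $\Gamma(w)\subseteq S$.

*Step 1: prepared conditions.* Define *prepared* conditions by recursion on stages. To a high promise $X=(\xi,M,L,\langle r_\alpha\rangle)$ attach the following data.

- Case 1: $|M_i|<\sup L$. Let $L_X=\{\rho\in L:\rho>|M_i|\}$. Let $D_X$ be the set of prepared conditions in $\mathbb P_\xi[M]$, and let $f_X=\Gamma$.
- Case 2: otherwise. Fix a small cofinal $S_X\subseteq M_i$. Let $L_X=L$. Let $D_X$ be the set of prepared conditions in $\mathbb P_\xi[M]$ covered by $S_X$, and let $f_X$ be constant.

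In both cases $f_X$ has fewer than $\rho$ values for each $\rho\in L_X$. Write $w^X=w\restriction(\xi,M)$. A condition $w$ is prepared if, for every high promise $X$ in $w$,

- for each $\rho\in L_X$, $w^X\le r_\alpha$ for some $(D_X,f_X)$-free $\alpha\in Z_\rho$;
- in Case 2, $S_X\subseteq\Gamma(w^X)$ and $S_X$ covers $w^X$.

These demands depend only on $w^X$. Hence if $w$ is prepared then so is $w^X$, and $w^X\in D_X$.

Prepared conditions are dense. The first demand can be met by Lemma 11(a),(c). The requirements for $S_X$ can be added by Observation 10(c). Each $\gamma\in M_i$ can be covered by passing to an extension, because $i$ is true, and the witness lies in $\mathbb P_\eta[M]$ because $M$ is closed. Repeat this $\omega$ times and take the union.

Fix a prepared $u\le q$ with $i\in{\rm dom}(s^u)$, and let $\delta=\delta^u$. Fix a light closed $M^*$ with $u\in\mathbb P[M^*]$. From now on $w$ and $w_\alpha$ denote prepared conditions of height $\delta$ in $\mathbb P[M^*]$.

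*Step 2: reductions.* Let $\pi$ be an injection on the coordinates in $M^*$ which fixes the low ones and sends the high ones into $\theta\setminus M^*$. Let $\pi w\in\mathbb P_\eta$ be $w\restriction\eta$ together with the value $s^w(k)$ at $\pi(k)$, for each high $k\in{\rm dom}(s^w)$. For closed $M\subseteq M^*$, let $\pi M$ consist of the low part of $M$ and the $\pi$-images of its high coordinates. This set is light and closed.

Define, by recursion on stages, when $v\in\mathbb P_\eta$ is a *reduction* of $w$. Require $\delta^v=\delta$ and $v\le\pi w$. Require also that for each high promise $X=(\xi,M,L,\langle r_\alpha:\alpha\in Z\rangle)$ in $w$, there is $(X',\delta)\in R^v$ as follows. The list of $X'$ is $\langle v_\alpha:\alpha\in Z'\rangle$ with $Z'\subseteq Z$, and each $v_\alpha$ is a reduction of some $w_\alpha\in\mathbb P_\xi[M]$ such that
$$w_\alpha\le r_\alpha\quad\text{and}\quad\Gamma(w)\text{ covers }w_\alpha.$$

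Claim. Let $K\subseteq M^*$ be closed, let $w\in\mathbb P[K]$, and let $t$ be a $\delta$-assignment compatible with $s^{\pi w}$. Then $w$ has a reduction in $\mathbb P_\eta[\pi K]$ whose assignment is compatible with $t$.

Argue by induction on the least $\zeta$ with $w\in\mathbb P_\zeta$. Start with $v=\pi w$ and extend it purely, keeping it compatible with $t$ and taking unions at limits. Treat each high promise $X=(\xi,M,L,\langle r_\alpha\rangle)$ of $w$ in turn, and within it each $\rho\in L_X$ in turn.

Given the current $v$, let $t'=t\cup s^v$. The assignment $t'\circ\pi$ extends $s^{w^X}$, and $w^X\in D_X$ is below some $r_\alpha$ with $\alpha\in Z_\rho$ being $(D_X,f_X)$-free. So there are a set $Z'_\rho\subseteq Z_\rho$ of size $\rho$ and conditions $w_\alpha\in D_X$ $(\alpha\in Z'_\rho)$ of height $\delta$ such that $w_\alpha\le r_\alpha$, $f_X(w_\alpha)=f_X(w^X)$, and $s^{\pi w_\alpha}$ is compatible with $t'$.

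In Case 1, $\Gamma(w_\alpha)=\Gamma(w^X)\subseteq\Gamma(w)$. In Case 2, $S_X\subseteq\Gamma(w)$ covers $w_\alpha$. So in both cases $\Gamma(w)$ covers $w_\alpha$. By the induction hypothesis choose reductions $v_\alpha\in\mathbb P_\eta[\pi M]$ of $w_\alpha$ compatible with $t'$. By Lemma 11(a) some $\alpha\in Z'_\rho$ is free in $\mathbb P$ for the sequence $\langle v_\alpha:\alpha\in Z'_\rho\rangle$. Replace $v$ by $v\cup v_\alpha$.

When all $\rho\in L_X$ have been treated, at most $\nu$ objects have been used. Since ${\rm cf}(\eta)=\lambda$, their stages are below some $\xi'<\eta$. As $\sup L_X=\sup L$, the tuple
$$X'=\Big(\xi',\ \pi M,\ L_X,\ \big\langle v_\alpha:\alpha\in\textstyle\bigcup_{\rho\in L_X}Z'_\rho\big\rangle\Big)$$
is a promise. By Lemma 11(b), $(X',\delta)$ may be added to $v$. This proves the Claim.

*Step 3: the common extension.* Let $v$ be a reduction of $u$, and let $r\le v$ be in $\mathbb P_\eta$. Take a $\mathbb P$-generic $G$ containing $r$. It need not contain $u$. Since $i$ is true, there is $y\ge\delta$ in $\bigcap_{\gamma\in\Gamma(u)}\dot A_\gamma^G$. Let $\mathcal U$ be the set of those $w$ which have a reduction in $G$ and satisfy $y\in\dot A^G_\gamma$ for all $\gamma\in\Gamma(w)$. Then $u\in\mathcal U$, and:

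$(*)$ If $w\in\mathcal U$, $X$ is a high promise in $w$, and $x\ge\delta$, then there are $\alpha\in Z$ and $w_\alpha\in\mathcal U$ with $w_\alpha\le r_\alpha$ and $x\notin E_\alpha$.

To see this, apply clause (2) to the promise $X'$ in a reduction of $w$ lying in $G$. It gives $\alpha$ with $v_\alpha\in G$ and $x\notin E_\alpha$. Now $w_\alpha\restriction\eta\in G$, the $\dot J_{\gamma\gamma'}$ are $\eta$-names, $\Gamma(w)$ covers $w_\alpha$, and $y\ge\delta$. Hence $y\in\dot A^G_\gamma$ for all $\gamma\in\Gamma(w_\alpha)$, so $w_\alpha\in\mathcal U$.

In $V[G]$ take a small elementary submodel $\mathcal N$ of a large $H(\chi)$, containing $\mathbb P,G,\mathcal U,\pi,u,r,y,i$, such that $\varepsilon=\mathcal N\cap\kappa$ is an ordinal. Let
$$\mathcal W=\mathcal N\cap\big((G\cap\mathbb P_\eta)\cup\mathcal U\big).$$
Let $r'$ have height $\varepsilon$, and let its coordinates and requirements be all those of the members of $\mathcal W$. Put
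$$s^{r'}(k)=\begin{cases}E_k\cap\varepsilon&\text{if $k$ is low},\\ E_{\pi(k)}\cap\delta&\text{if $k\ne i$ is high},\\ (E_{\pi(i)}\cap\delta)\cup\{y\}&\text{if }k=i.\end{cases}$$
By $\kappa$-closure $r'\in V$. Since $\pi w\in G$ for $w\in\mathcal U$, the triple $r'$ is below every member of $\mathcal W$. In particular it is below $u$ and $r$, and it inherits clause (3). It remains to check (1) and (2).

A low requirement of $r'$ belongs to some $p\in G\cap\mathbb P_\eta\cap\mathcal N$. For $x<\varepsilon$, elementarity gives $p'\le p$ in $G\cap\mathbb P_\eta\cap\mathcal N$ of height above $x$. The instance at $x$ holds in $p'$, hence in $r'$.

A high requirement belongs to some $w\in\mathcal U\cap\mathcal N$, and its instances below $\delta$ hold in $w$. The only further instance of (1) is the point $y$ at coordinate $i$. For $\gamma\in\Gamma(w)$ we have $y\in\dot A^G_\gamma$, so $y\in\dot A_\gamma[p]$ for some $p\in G\cap\mathbb P_\eta\cap\mathcal N$. The instances of (2) at $x\in[\delta,\varepsilon)$ follow from $(*)$ and elementarity. So $r'$ is a condition, and $y\in s^{r'}(i)\setminus\delta^q$. $\square$

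The last lemma collects what has been diagonalized.

**Lemma 15.** In $V[G]$, $\mathfrak p_\kappa=\nu$, $\mathfrak t_\kappa\ge\lambda$, $\mathfrak b_\kappa=\mu$ and $2^\kappa=\theta$.

Proof: Observation 10(a) and Lemma 12 give $2^\kappa=\theta$. Lemmas 12 and 13 give $\mathfrak p_\kappa\le\nu$.

If $i$ is true, then $E_i$ is unbounded by Lemma 14. By Observation 10(c) and clause (1), it is a pseudo-intersection of the sets $(\dot A^i_\gamma)^G$. By the $\kappa^+$-cc, any fewer than $\mu$ subsets of $\kappa$ have $\eta$-names for a single good $\eta$. So every SIP family of size less than $\nu$ is given by a true short coordinate. Likewise every $\subseteq^*$-decreasing sequence in $[\kappa]^\kappa$ of regular length in $[\nu,\lambda)$ is given by a true long coordinate. Hence $\mathfrak p_\kappa\ge\nu$ and $\mathfrak t_\kappa\ge\lambda$.

Now let $i$ be the club coordinate of stage $\eta$. There is a true coordinate of stage $\eta$, namely one listing a single name for $\kappa$. So Lemma 14 shows that each $\dot A^i_\gamma$ is forced by $\mathbb P$ to be unbounded. Conversely, every $\eta$-name forced by $\mathbb P$ to be unbounded is listed in $i$, by Observation 10(b).

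Given $q_0$ with $i\in{\rm dom}(s^{q_0})$, choose $q_{n+1}\le q_n$ of greater height so that $\dot A^i_\gamma[q_{n+1}]$ meets $[\delta^{q_n},\delta^{q_{n+1}})$ whenever $(i,\gamma,\beta)\in R^{q_n}$. Let $y$ be the height of the union. Raise the height by one, putting $y$ into the value at $i$ and nowhere else. Clause (1) holds by construction, and clause (2) holds at $y$ because of (3). Thus $E_i$ is unbounded, and it is almost contained in the set of limit points of each $(\dot A^i_\gamma)^G$.

It follows that $x\mapsto\min(E_i\setminus(x+1))$ eventually dominates every function whose club of closure points has a name listed in $i$. Any fewer than $\mu$ functions are handled at one good stage, and there are $\mu$ good stages. So $\mathfrak b_\kappa=\mu$. $\square$

The main theorem can now be proved. Its case (i) recovers the values in [7, Theorem 14].

**Theorem 16.** Let $N$ be a countable transitive model of ZFC + GCH. In $N$, let $\kappa<\nu\le\lambda\le\mu\le\theta$ be uncountable cardinals with $\kappa,\lambda,\mu$ regular and ${\rm cf}(\theta)>\kappa$. Suppose that one of the following holds:

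(i) $\nu=\lambda$;

(ii) ${\rm cf}(\nu)<\kappa$, or $\nu$ is inaccessible;

(iii) $\kappa<{\rm cf}(\nu)<\nu$ and $\lambda=\nu^+$.

Then some cofinality preserving extension of $N$ satisfies
$$\mathfrak p_\kappa=\nu\ \wedge\ \mathfrak t_\kappa=\lambda\ \wedge\ \mathfrak b_\kappa=\mu\ \wedge\ 2^\kappa=\theta.$$
The extension can be chosen to satisfy $\kappa^{<\kappa}=\kappa$ if and only if ${\rm cf}(\theta)\ge\lambda$.

Proof: First suppose ${\rm cf}(\theta)\ge\lambda$. As in [7], add $\theta^+$ subsets of $\lambda$ to $N$ with conditions of size less than $\lambda$. In the resulting model $V$, the GCH holds below $\lambda$, $\theta^{<\lambda}=\theta$, and $2^\lambda>\theta$.

If $\nu<\lambda$, force with $\mathbb P$. Cofinalities and $\kappa^{<\kappa}=\kappa$ are preserved, and Lemma 15 applies. Since $2^\lambda>2^\kappa$, Fact 1(b) gives $\mathfrak t_\kappa\le\lambda$.

If $\nu=\lambda$, use the same forcing without promises. There are then no long coordinates, and Steps 1 and 2 of Lemma 14 are trivial. The proof of Lemma 15 gives $\mathfrak p_\kappa\ge\lambda$, $\mathfrak b_\kappa=\mu$ and $2^\kappa=\theta$. Again $\mathfrak t_\kappa\le\lambda$.

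Now suppose ${\rm cf}(\theta)<\lambda$. Apply the first case with $\mu$ in place of $\theta$, and then add $\theta$ Cohen reals. By Lemma 2 the three invariants keep their values. Over $V$ the two forcings together are $\kappa^+$-cc and have size $\theta$, and $\theta^\kappa=\theta$ in $V$. So $2^\kappa=\theta$. In this case $\kappa^{<\kappa}=\kappa$ is impossible, since Fact 1(b) would give $2^{{\rm cf}(\theta)}=\theta$, contrary to König's theorem. $\square$

**Corollary 17.**

(a) It is consistent with CH that $\mathfrak p_{\omega_1}=\aleph_\omega<\mathfrak t_{\omega_1}=\aleph_{\omega+1}$. Under CH no smaller value of $\mathfrak p_{\omega_1}$ allows $\mathfrak p_{\omega_1}<\mathfrak t_{\omega_1}$.

(b) Let $\nu>\kappa$ be a limit cardinal in a model of GCH. Some cofinality preserving extension satisfies $\kappa^{<\kappa}=\kappa$ and $\mathfrak p_\kappa=\nu<\mathfrak t_\kappa$ if and only if ${\rm cf}(\nu)\ne\kappa$.

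(c) It is consistent that $\mathfrak t_{\omega_1}=\omega_3$ and $2^{\omega_1}<2^{\omega_2}$. So Fact 1(b) fails without $\kappa^{<\kappa}=\kappa$.

Proof: For (a) and (b), take $\lambda=\mu=\theta=\nu^+$ and use Theorem 6 and Fact 1(c). For (c), take $\kappa=\omega_1$, $\nu=\lambda=\mu=\omega_3$ and $\theta=\aleph_{\omega_2}$. $\square$

Two cases remain undecided under $\kappa^{<\kappa}=\kappa$. One is whether $\mathfrak p_\kappa<\mathfrak t_\kappa$ is possible when $\mathfrak p_\kappa$ is a successor cardinal above $\kappa^{+\omega}$. The other is whether $\lambda>\nu^+$ can be allowed in case (iii) of Theorem 16.
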